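\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\newcommand{\iHom}{R\mathscr{H}\mathrm{om}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Fl}{\mathbf{F}_\ell}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
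\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The six functors for arbitrary morphisms of quasicompact rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a category of \'etale sheaves on quasicompact separated rigid spaces that is stable under all six operations, for all morphisms, over a nonarchimedean field of any characteristic. The coefficients are finite and prime to the residue characteristic. These sheaves have finite stalks and finite cohomology, satisfy biduality, and are lisse along a finite stratification. They include Huber's constructible sheaves and, in characteristic zero, the Zariski-constructible sheaves. Over a perfect field, such a complex is Zariski-constructible exactly when it and its Verdier dual are overconvergent. This replaces properness in the direct image theorem of Bhatt and Hansen by a necessary and sufficient condition.
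\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The goal of this paper is a theory of constructible sheaves in rigid geometry with no restriction on the morphisms or on the characteristic. Fix a nonarchimedean field $K$ with completed algebraic closure $C$, a prime $\ell$ invertible in the residue field, and $\Lambda=\ZZ/\ell^n$. By a \emph{space} we mean a quasicompact separated rigid space over $K$, regarded as an adic space. All functors are derived.

Bhatt and Hansen \cite[Theorem 1.6]{BH} proved that in characteristic zero, Zariski-constructible complexes are preserved by pullbacks, duality, $\otimes$, $\iHom$ and proper direct images. They also treat direct images of lisse complexes along Zariski-compactifiable maps. Most maps between affinoids are of neither kind, and the inclusion of one closed disc in a larger one already takes the constant sheaf out of their category. A category that is stable under all direct images has to contain the following objects.

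\begin{definition}[Moderate complexes]\label{def:mod}
Suppose first that $K=C$. As $X$ runs over all spaces, let $D^b_m(X,\Lambda)\subset D^b(X,\Lambda)$ be the smallest thick subcategories that contain the constant sheaves $\Fl$ and are preserved by $f_*$ and $f_!$ for every morphism $f$. For general $K$, let $D^b_m(X,\Lambda)$ consist of the bounded complexes whose pullback to $X_C$ lies in $D^b_m(X_C,\Lambda)$. We call these complexes \emph{moderate}. A locally closed subset $S\subset X$ is \emph{moderate} if the constant sheaf on $S$, extended by zero, is moderate.
\end{definition}

\begin{example}
Let $j$ be the inclusion of the closed unit disc in $\PP^1$. The cone of $j_!\Lambda\to j_*\Lambda$ is a skyscraper sheaf at a rank two point. It is moderate, but it is neither Zariski-constructible nor constructible in Huber's sense.
\end{example}

Our main theorem says that nothing more needs to be added. For $x\in X$, let $r(x)$ be the transcendence degree of the residue field of the valuation ring $K_x^+$ over the residue field of $K$. For a closed subset $Z\subset X$, put $\dim Z=\max_{z\in Z}r(z)$, with $\dim\emptyset=-1$.

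\begin{theorem}[The six functors for moderate sheaves]\label{main}
Let $X$ be a space of dimension $d$.
\begin{enumerate}
\item \emph{Sheaves:} A bounded complex is moderate if and only if its cohomology sheaves are. Moderate sheaves form a weak Serre subcategory, and moderateness can be checked after pullback along any surjective morphism of spaces.
\item \emph{Examples:} Huber-constructible sheaves are moderate. So are the analytifications of constructible sheaves on $\Spec \mathcal{O}(X)$ if $X$ is affinoid, and all Zariski-constructible sheaves if $\operatorname{char}K=0$.
\item \emph{Direct and inverse images:} For every morphism $f$ of spaces, the functors $f^*$, $f_*$, $f_!$ and $f^!$ preserve $D^b_m$.
\item \emph{Verdier duality:} The dualizing complex $\omega_X$ is moderate. The functor $\DD=\iHom(-,\omega_X)$ preserves $D^b_m$, satisfies biduality there, and exchanges $f_*$ with $f_!$ and $f^*$ with $f^!$.
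\item \emph{$\otimes$ and $\iHom$:} If $A,B\in D^b_m(X,\Lambda)$ and $A$ has finite Tor dimension (automatic for $\Lambda=\Fl$), then $A\otimes B$ and $\iHom(A,B)$ are moderate.
\item \emph{Finiteness:} A moderate complex $A$ has finite stalks, and $H^*(X_C,A)$ and $H^*_c(X_C,A)$ are finite.
\item \emph{Stratification:} For every moderate $A$ there are closed moderate subsets
\[X=Z_d\supset Z_{d-1}\supset\dots\supset Z_0\supset Z_{-1}=\emptyset,\]
with $\dim Z_i\le i$ and $Z_0$ finite, such that $A$ is lisse on each $Z_i\smallsetminus Z_{i-1}$.
\end{enumerate}
On moderate complexes, all these operations commute with extension of the ground field.
\end{theorem}

The second result locates the Zariski-constructible complexes inside $D^b_m$. Recall that a complex is \emph{overconvergent} if all specialization maps between its stalks are isomorphisms.

\begin{theorem}[A criterion for Zariski-constructibility]\label{recog}
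Assume that $K$ is perfect. A moderate complex $A$ is Zariski-constructible if and only if both $A$ and $\DD A$ are overconvergent.
\end{theorem}

\begin{corollary}\label{zccor}
Assume that $K$ is perfect. The categories $D^b_m\cap D^b_{zc}$, which equal $D^b_{zc}$ in characteristic zero, are stable under $f^*$, $f^!$, $\DD$ and the operations of Theorem~\ref{main}(5). For $A$ in this category and \emph{any} morphism $f$ of spaces, $f_!A$ is Zariski-constructible if and only if it is overconvergent. This condition holds whenever $f$ is proper.
\end{corollary}

For our spaces and coefficients, the stability assertions of \cite[Theorem 1.6]{BH} are the case of characteristic zero and proper $f$. (For a Zariski-open immersion $j$ and a lisse $L$, use $j_*L=\iHom(j_!\Lambda,j_!L)$.) Here is a further application.

\begin{corollary}[Tubular neighborhoods]\label{tube}
Let $X$ be a space over $C$, let $Z$ be the zero locus of $f_1,\dots,f_m\in\mathcal{O}(X)$, and put $T_\varepsilon=\{|f_1|,\dots,|f_m|\le\varepsilon\}$. For every moderate $A$, the map $R\Gamma(T_\varepsilon,A)\to R\Gamma(Z,A)$ is an isomorphism for all sufficiently small $\varepsilon\in|C^\times|$.
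\end{corollary}

\begin{remark}[The hypotheses]
The assumption on $\ell$ cannot be dropped from Theorem~\ref{main}: if $\ell$ is the residue characteristic, then $H^1(-,\Fl)$ of the closed disc over $C$ is infinite. The results of \cite{BH} for proper maps do allow such $\ell$, and we say nothing new about that case. Since moderateness is local, it makes sense on any rigid space, and those assertions above that are local extend accordingly. Coefficients $\ZZ/N$ with $N$ invertible in the residue field are handled one prime at a time.
\end{remark}

\begin{remark}[Earlier work]
Huber's constructible sheaves are stable under $f_!$ for smooth $f$ \cite{Hub96}. For general $f$, Huber proved constructibility theorems over a base of dimension at most one, with the full statements requiring characteristic zero or algebraizability \cite{Hub98a,Hub98b,Hub07}. Kato \cite{Kato} treats $f_!$ over bases of any dimension, for algebraizable data and after a modification of the base. For constant coefficients, Corollary~\ref{tube} is due to Huber in characteristic zero \cite{Hub98b}, and it is known for algebraizable pairs in any characteristic; see \cite{Ito}.

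The closest work is that of Gaisin and Welliaveetil \cite{GW}. Following suggestions of Scholze, they define constructibility through nearby cycles. Their constructible complexes are stable under $f^*$, $f_*$ and $f_!$, but they show by examples that stability fails for $\otimes$, $\iHom$, $f^!$ and duality. Their duality theorem and Berkovich's finiteness theorem \cite{Ber15} are our main inputs. In characteristic zero, the formalism of \cite{BH} has since been developed in other directions, such as duality for proper maps \cite{LRZ} and the decomposition theorem \cite{Yang}. In positive characteristic, Zariski-constructible sheaves on an affinoid need not be algebraic (see \cite{GZ}), and we do not claim that all of them are moderate.
\end{remark}

We now describe the proofs. The obstacle to stability under $\otimes$ is that $f_*$ has no projection formula. The substitute is an exact triangle for $f_*A\otimes g_*B$ (Proposition~\ref{kunneth}), which exists because the generalizations of a point of an analytic adic space form a chain. Together with \cite{GW} it yields all six operations. In particular, endomorphism rings of moderate complexes are finite over $C$, and the stratification is extracted from this fact. Supports and truncations are shown to be moderate by two nilpotence arguments. The first is in the style of Mathew's descendability \cite{Mat}, and the second uses Quillen's device of killing differentials by taking $\ell$-th powers \cite{Qui}. Finally, Theorem~\ref{recog} rests on a theorem of Chow type for moderate sets (Theorem~\ref{chow}). The picture is modelled on the relation between $\mathbf{R}$-constructible and $\mathbf{C}$-constructible sheaves \cite{KS}.

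\subsection*{Conventions}
Nonarchimedean fields are complete and nontrivially valued. We write $\BB^e$ for the closed unit polydisc and $(K_x,K_x^+)$ for the completed residue field at $x$. A complex is \emph{lisse} if it is bounded and its cohomology sheaves are locally constant with finite stalks. It is \emph{Zariski-constructible} if it is lisse on each member of a finite partition into Zariski locally closed subsets. For a locally closed $S\subset X$, we write $A_S$ for the extension by zero of $A|_S$. The \emph{support} $\Supp A$ is the complement of the largest open set on which $A$ vanishes. We put $\omega_X=\pi^!\Lambda$, where $\pi:X\to\Spa K$. Over $C$ we omit Tate twists.

\section{The six functors}\label{sec:six}

In this section we prove the stability assertions. From here until \S\ref{ss:general} we assume $K=C$ and $\Lambda=\Fl$.

\subsection{Recollections}

We use the following results from \cite{Hub96} about a morphism $f:Y\to X$ of spaces.
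\begin{itemize}
\item There is a factorization $f=\overline f\circ\iota$, where $\iota:Y\to\overline Y$ is a quasicompact open immersion of analytic adic spaces and $\overline f$ is proper, and $f_!=\overline f_*\iota_!$ (\S5.1, \S5.4). The functors $f_!$ and $\overline f_*$ have finite cohomological dimension and satisfy base change and the projection formula (5.4.6, 5.5.8, 5.5.9).
\item On $D^+$, the functor $f_*$ commutes with every base change of spaces and with extension of the ground field (4.1.1). It preserves overconvergence (8.2.3).
\item The functor $f_!$ has a right adjoint $f^!$. If $f$ is smooth of relative dimension $e$, then $f^!=f^*(e)[2e]$, by means of a trace map compatible with base change (7.1.1, 7.3.4, 7.5.3). Formally, $\DD f_!=f_*\DD$ and $\DD f^*=f^!\DD$.
\item The cohomological dimension of $X$ is at most $2\dim X$ (2.8.3). Cohomology is continuous with respect to cofiltered intersections of quasicompact opens (\S2.4).
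\end{itemize}
Apart from the bound $2\dim X$, these hold over any $K$.

For a formal model $\mathfrak X$ of $X$, let $\psi_{\mathfrak X}$ be the nearby cycles functor, that is, the direct image to the \'etale site of the special fibre. Following \cite{GW}, call $A\in D^b(X,\Lambda)$ \emph{semi-constructible} if $\psi_{\mathfrak U}(A|_U)$ is constructible for every \'etale morphism of spaces $U\to X$ and every formal model $\mathfrak U$ of $U$. Such complexes form a thick subcategory and have finite cohomology groups.

\begin{theorem}[Berkovich, Gaisin--Welliaveetil]\label{GW}
The constant sheaf $\Lambda$ is semi-constructible. Semi-constructible complexes are preserved by $f_*$, $f_!$ and $\DD$. For such a complex $A$, the map $A\to\DD\DD A$ is an isomorphism, and $\psi_{\mathfrak X}\DD A\cong\DD\psi_{\mathfrak X}A$ for every formal model $\mathfrak X$.
\end{theorem}
\begin{proof}
The first assertion is the main theorem of \cite{Ber15}. The others are proved in \cite[\S\S3--5]{GW} and summarized in \cite[\S1]{GW}. There is no hypothesis on the characteristic of $C$.
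\end{proof}

In particular, moderate complexes are semi-constructible.

\subsection{Tensor products}

\begin{lemma}\label{stalk}
Let $j:W\to P$ be a quasicompact open immersion of analytic adic spaces, let $x$ be a geometric point of $P$, and let $A\in D^b(W,\Lambda)$. If no generalization of $x$ lies in $W$, then $(j_*A)_x=0$. Otherwise $(j_*A)_x=A_{x'}$, where $x'$ is the most special generalization of $x$ in $W$. Consequently $j_*$ is exact, it commutes with base change, and
\[j_*A\otimes j_*B\cong j_*(A\otimes B).\]
\end{lemma}
\begin{proof}
The strict localization of $P$ at $x$ is $\Spa(L,L^+)$ with $L$ separably closed, and $(j_*A)_x$ is the cohomology of the preimage of $W$ in it \cite[2.6.1]{Hub96}. This preimage is a quasicompact open subset of a chain. So it is either empty or the strict localization at $x'$. This proves the formula, and the consequences are checked on stalks. For base change, note that a morphism of analytic adic spaces induces surjections on strict localizations.
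\end{proof}

It follows that $f_*=\overline f_*\iota_*$ preserves bounded complexes.

\begin{proposition}[The K\"unneth triangle]\label{kunneth}
Let $f:Y\to X$ and $g:Z\to X$ be morphisms of spaces, and let $p,q,h$ be the projections from $Y\times_XZ$ to $Y$, $Z$, $X$. For bounded complexes $A$ on $Y$ and $B$ on $Z$ there is an exact triangle
\[f_*A\otimes g_*B\to f_*(A\otimes f^*g_*B)\oplus g_*(g^*f_*A\otimes B)\to h_*(p^*A\otimes q^*B).\]
\end{proposition}
\begin{proof}
Write $f=\overline f\iota$ and $g=\overline g\kappa$. Let $P=\overline Y\times_X\overline Z$, with projections $\overline p,\overline q,\overline h$. Put $A'=\overline p^*\iota_*A$, $B'=\overline q^*\kappa_*B$ and $E=A'\otimes B'$. Proper base change and the projection formula give $\overline h_*E=f_*A\otimes g_*B$.

Consider the quasicompact opens $U=Y\times_X\overline Z$ and $V=\overline Y\times_XZ$ of $P$. By Lemma~\ref{stalk}, $A'$ is a direct image from $U$ and $B'$ is a direct image from $V$. So both are direct images from $U\cup V$, and by the same lemma so is $E$. The Mayer--Vietoris triangle therefore reads
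\[E\to j_{U*}(E|_U)\oplus j_{V*}(E|_V)\to j_{U\cap V*}(E|_{U\cap V}).\]
Apply $\overline h_*$. The map $U\to Y$ is proper, and the direct image of $E|_U$ under it is $A\otimes f^*g_*B$, again by proper base change and the projection formula. The term for $V$ is symmetric, and $U\cap V=Y\times_XZ$.
\end{proof}

Call a constant sheaf $\Lambda$ \emph{elementary of length $0$}. If $A$ is elementary of length $m$, call $f_*A$ and $f_!A$ elementary of length $m+1$. The elementary complexes on $X$ generate $D^b_m(X,\Lambda)$ as a thick subcategory.

\begin{corollary}\label{tensor}
Moderate complexes are stable under $f^*$, under extension of the algebraically closed ground field, and under $\otimes$.
\end{corollary}
\begin{proof}
By base change, the first two operations carry elementary complexes to elementary complexes of the same length. We show that a tensor product of two elementary complexes is moderate, by induction on the sum of the lengths. This is clear if one factor is $\Lambda$. If one factor is $f_!A$, use $f_!A\otimes B=f_!(A\otimes f^*B)$. The remaining case is $f_*A\otimes g_*B$. In the other two terms of the K\"unneth triangle, each tensor product has elementary factors of smaller total length.
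\end{proof}

\subsection{Verdier duality}

The use of Gabber's uniformization theorem and hypercovers in the next proof follows \cite{Ber15} and \cite{GW}.

\begin{proposition}\label{omega}
Let $i:Z\to\BB^e$ be a closed immersion. Then $i_*\omega_Z$ lies in the thick subcategory generated by the complexes $g_*\Lambda$, where $g:Y\to\BB^e$ is a morphism from a smooth space. Consequently $\omega_X$ is moderate and overconvergent for every space $X$.
\end{proposition}
\begin{proof}
Let $j$ be the inclusion of the complement of $Z$. By the triangle $i_*\omega_Z\to\Lambda[2e]\to j_*\Lambda[2e]$, it suffices to treat $j_*\Lambda$.

Call a space over $\BB^e$ \emph{adapted} if it is a finite disjoint union of smooth affinoids, on each of which the preimage of $Z$ is either everything or the support of a strict normal crossings divisor. We claim that every space $Y$ over $\BB^e$ receives a surjection from an adapted one. We may assume $Y=\Spa R$ with $R$ a domain. The ring $R$ is excellent. By Gabber's theorem \cite[VII, 1.1]{ILO}, there are finitely many regular $R$-schemes $\mathcal Y_a$ of finite type which cover $\Spec R$ in the alteration topology, and on which the preimage of $Z$ has the required form. Such a cover is refined by a Zariski cover of a proper surjective $R$-scheme \cite[II, \S3]{ILO}, whose analytification is quasicompact and surjects onto $Y$. So finitely many affinoid opens of the $\mathcal Y_a^{\mathrm{an}}$ already cover $Y$. They are smooth, as are the intersections of the components of the divisor, because regular rigid spaces over $C$ are smooth. This proves the claim.

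Surjections of spaces are of universal cohomological descent: direct images commute with base change, and a surjection acquires a section after base change along itself. By \cite[5.3.5 and 6.2]{Del}, there is a hypercover $g_\bullet:Y_\bullet\to\BB^e$ by adapted spaces, and it satisfies cohomological descent. Thus $j_*\Lambda$ is the totalization of the complexes $g_{m*}j_{m*}\Lambda$, where $j_m$ is the base change of $j$. By Poincar\'e duality, $j_{m*}\Lambda=\iHom(j_{m!}\Lambda,\Lambda)$ is a finite extension of shifts of constant sheaves on smooth closed subspaces of $Y_m$. So each partial totalization $T_N$ lies in the required subcategory.

The cone $Q$ of $j_*\Lambda\to T_N$ lies in $D^{\ge N}$. The group $\Hom(Q,j_*\Lambda[1])$ is dual to $H_c^{2e-1}(\BB^e,j_!j^*Q)$, so it vanishes for $N\ge2e$. Hence $j_*\Lambda$ is a summand of $T_N$.

For the last assertion, both properties can be checked on a finite affinoid cover. For moderateness this follows from the Mayer--Vietoris triangle.
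\end{proof}

\begin{theorem}\label{six}
Moderate complexes are stable under $\DD$, $f^!$ and $\iHom$. On moderate complexes,
\[\DD f_*=f_!\DD,\qquad f^!=\DD f^*\DD,\qquad \iHom(A,B)=\DD(A\otimes\DD B).\]
In particular $\Hom(A,B)$ is finite for moderate $A$ and $B$.
\end{theorem}
\begin{proof}
By Theorem~\ref{GW} we have $\DD f_*A=\DD f_*\DD\DD A=\DD\DD f_!\DD A=f_!\DD A$. Together with $\DD f_!=f_*\DD$ and $\DD\Lambda=\omega$, this shows by induction on length that the dual of an elementary complex is moderate. The other two formulas follow from biduality, and Corollary~\ref{tensor} finishes the proof.
\end{proof}

\begin{proposition}\label{theta}
Let $C'/C$ be an extension of algebraically closed nonarchimedean fields, and let $a:X_{C'}\to X$ be the projection. On moderate complexes, $a^*$ commutes with $\DD$, and hence with all six operations.
\end{proposition}
\begin{proof}
Base change for compactly supported cohomology gives a map $a^*\omega_X\to\omega_{X_{C'}}$. Pulling back the pairing $A\otimes\DD A\to\omega_X$ then gives $\theta_A:a^*\DD A\to\DD a^*A$. Let $\mathcal G$ be the class of moderate $A$ for which $\theta_A$ is an isomorphism. It is thick.

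By biduality, a pairing of moderate complexes which identifies one of them with the dual of the other also does so in the opposite order. Hence $\mathcal G$ is stable under $\DD$. Under the isomorphism $\DD f_!=f_*\DD$ we have $\theta_{f_!A}=f_*\theta_A$. So $\mathcal G$ is stable under $f_!$, and therefore under $f_*=\DD f_!\DD$. By Poincar\'e duality, $\mathcal G$ contains $\Lambda$ on every smooth space. By Proposition~\ref{omega} it contains $i_*\omega_Z$, and so also its dual $i_*\Lambda$. Thus $\theta_\Lambda$ is an isomorphism on every affinoid $Z$, and hence on every space. So $\mathcal G$ contains all elementary complexes.
\end{proof}

\section{The structure of moderate sheaves}

In this section we show that moderate complexes admit stratifications and truncations, and then complete the proof of Theorem~\ref{main}.

\subsection{Supports}

Call a nonarchimedean field \emph{small} if it has a countable dense subset.

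\begin{lemma}\label{small}
\begin{enumerate}
\item Every moderate complex on $X$ is the pullback of a moderate complex on a model of $X$ over a small algebraically closed subfield of $C$.
\item If $C$ is small, then every sheaf of $\Lambda$-modules on $X$ has injective dimension at most $2\dim X+3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A finite diagram of spaces is described by finitely many power series, so it is defined over a small algebraically closed subfield. By base change, elementary complexes descend. Cohomology is invariant under extension of algebraically closed fields, so pullback along such an extension is fully faithful on $D^b$. Hence cones and summands of descending objects also descend, after enlarging the subfield.

(2) Put $d=\dim X$. A Huber-constructible sheaf $F$ is a finite extension of sheaves $L_T$, where $T=U\smallsetminus U'$ for quasicompact opens $U'\subset U$ and $L$ is lisse on $T$. Let $i:T\to U$ be the inclusion. For a sheaf $G$, the complex $i^!(G|_U)$ lies in degrees $0$ and $1$ by Lemma~\ref{stalk}, and $\Ext^k(L_T,G)=H^k(T,L^\vee\otimes i^!(G|_U))$. So $\Ext^k(F,G)=0$ for $k>2d+1$.

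The sheaves $P=u_!\Lambda$, with $u:V\to X$ \'etale and $V$ affinoid, are Huber-constructible generators. Let $P'\subset P$ be any subsheaf. Every germ of $P$ comes from one of the countably many tautological sections $\sum c_i[v_i]$ over the spaces $V\times_X\dots\times_XV$. The locus where such a section lies in $P'$ is open. Since $C$ is small, this locus is a countable union of quasicompact opens. Thus $P'$ is the union of an increasing sequence of Huber-constructible subsheaves. The Milnor sequence gives $\Ext^k(P',G)=0$ for $k>2d+2$, so $\Ext^k(P/P',G)=0$ for $k>2d+3$. Now apply Baer's criterion.
\end{proof}

\begin{proposition}\label{support}
Let $A$ be moderate, and put $S=\Supp A$ and $R=\iHom(A,A)$. Then $\Lambda_S$ lies in the thick subcategory generated by the $R^{\otimes m}$ with $m\ge1$. In particular $S$ is moderate. The formation of $S$ commutes with extension of the ground field.
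\end{proposition}
\begin{proof}
The germ of $\mathrm{id}_A$ in $\cH^0(R)$ is nonzero exactly at the points of $S$, and $R$ vanishes outside $S$. So $S=\{x:R_x\ne0\}$. With Proposition~\ref{theta}, this proves the last assertion and lets us assume that $C$ is small. Put $N=2\dim X+3$.

Let $c:I\to\Lambda_S$ be the fibre of the unit $\Lambda_S\to R$. As $\Lambda$ is a field, the unit is split injective on each stalk, so $c$ is zero on each stalk. Hence $c^{\otimes(N+1)}:I^{\otimes(N+1)}\to\Lambda_S$ is a composite of $N+1$ maps that vanish on cohomology sheaves. A map to a shifted injective sheaf is determined by its effect on cohomology sheaves. By induction on $k$, a composite of $k$ maps vanishing on cohomology sheaves, followed by any map to a complex of $k$ injective sheaves, is therefore zero. By Lemma~\ref{small}(2), $c^{\otimes(N+1)}=0$.

So $\Lambda_S$ is a summand of the cone of $c^{\otimes(N+1)}$. This cone is an extension of the complexes $R\otimes I^{\otimes k}$ with $0\le k\le N$, and each of them is a finite extension of shifts of positive tensor powers of $R$.
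\end{proof}

For a closed subset $Z\subset X$, let $N(A,Z)$ be the closed set of points of $Z$ near which $A|_Z$ is not lisse. Lisse complexes on $Z$ are the same as dualizable ones \cite[Tag 0FPV]{Stacks}. Therefore
\begin{equation}\label{nonlisse}
N(A,Z)=\Supp\operatorname{cone}\bigl(\iHom(A_Z,\Lambda_Z)\otimes A_Z\to\iHom(A_Z,A_Z)\bigr).
\end{equation}

\begin{corollary}\label{Nmod}
If $A$ and $Z$ are moderate, then $N(A,Z)$ is moderate, and its formation commutes with extension of the ground field.\qed
\end{corollary}

\subsection{Stratifications}

We use some standard facts on valuations. One has $r(x)\le\dim X$, and the value group of $x$ has finite rational rank over $|C^\times|$. A proper specialization strictly lowers $r$. For a morphism $f$ one has $r(x)\ge r(f(x))$, with equality if $f$ is finite or \'etale. The Gauss point $\eta\in\BB^r$ has $r(\eta)=r$, and it is the only point reducing to the generic point of the affine space over the residue field. The next lemma lets us spread out from $\eta$, in the spirit of the weakly Shilov points of \cite[\S2]{BH}.

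\begin{lemma}[Spreading out]\label{spread}
Let $g:X\to\BB^r$ be a morphism and let $Q$ be a moderate complex on $X$ that vanishes on $g^{-1}(\eta)$. Then $Q$ vanishes on $g^{-1}(V)$ for some open neighborhood $V$ of $\eta$.
\end{lemma}
\begin{proof}
The complex $M=g_!(Q\otimes\DD Q)$ is moderate, and it vanishes at $\eta$ by base change. Let $\psi$ be the nearby cycles functor for the standard model of $\BB^r$. If $\mathfrak U$ is affine and \'etale over that model, then the intersection of the tubes of the dense opens of its special fibre lies over $\eta$. By continuity of cohomology, the generic stalk of $\psi M$ is zero. As $\psi M$ is constructible, it vanishes on a dense open set, and so does $\psi\DD M=\DD\psi M$. Let $V$ be the tube of that open set. Then $R\Gamma(V,\DD M)=0$. But $\DD M=g_*\iHom(Q,Q)$, so the identity of $Q$ vanishes on $g^{-1}(V)$.
\end{proof}

\begin{lemma}\label{dimzero}
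Let $Z\subset X$ be closed and moderate of dimension $0$. Then $Z$ is finite, and every moderate complex $A$ has finite stalks at the points of $Z$.
\end{lemma}
\begin{proof}
The spectral space $Z$ has no proper specializations, so it is profinite. Its ring of locally constant functions $H^0(X,\Lambda_Z)$ is finite. Hence $Z$ is finite, and each of its points $z$ is a closed moderate subset.

Sheaves on $\{z\}$ are discrete modules over the absolute Galois group $G$ of the henselization of $(K_z,K_z^+)$ \cite[2.3.10]{Hub96}. The residue field of $K_z^+$ is algebraically closed. By ramification theory, $G$ has a closed normal subgroup $P$ of order prime to $\ell$ with $G/P\cong\ZZ_\ell^a$ for some finite $a$. Let $M$ be the complex of $G$-modules given by $A$. Every open subgroup $H\subset G$ arises from a point over $z$ of an affinoid \'etale over $X$, and that point is again closed and moderate. By Theorem~\ref{six}, both $H^*(H,M)$ and $\End_{D(H)}(M)$ are finite.

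For $H$ open and normal in $G$, averaging over $P\cap H$ is an idempotent endomorphism of $M$. There are only finitely many of these, and each class in $H^*(M)$ is fixed by all sufficiently small $H$. So $M\cong M^{P\cap H}$ for some $H$. The abelian group $\Gamma=H/(P\cap H)\cong\ZZ_\ell^a$ then acts on $M$ by automorphisms in $D(H)$. By finiteness of $\End_{D(H)}(M)$, a subgroup $\Gamma'$ of finite index, necessarily open, acts trivially on $H^*(M)$.

Suppose that $H^i(M)$ is infinite, with $i$ minimal. In the spectral sequence for $H^*(\Gamma',M)$, the term $H^0(\Gamma',H^i(M))$ is infinite, and the finitely many differentials leaving it have finite targets. So $H^i(\Gamma',M)$ is infinite. This is the cohomology of the preimage of $\Gamma'$ in $H$, a contradiction.
\end{proof}

\begin{theorem}\label{strat}
Let $A$ be moderate and let $Z\subset X$ be nonempty, closed and moderate. Then $\dim N(A,Z)<\dim Z$.
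\end{theorem}
\begin{proof}
Let $r=\dim Z$, and fix $z\in Z$ with $r(z)=r$. We must show that $A|_Z$ is lisse near $z$. After shrinking $X$, choose $g_1,\dots,g_r\in\mathcal O^+(X)$ whose residues at $z$ are algebraically independent. They define a map $g:X\to\BB^r$ with $g(z)=\eta$. Every point $z'$ of $Z_\eta=Z\cap g^{-1}(\eta)$ has $r(z')=r$. In particular there are no specializations within $Z_\eta$.

Let $C'$ be a completed algebraic closure of $K_\eta$, and let $X'=X\times_{\BB^r}\Spa C'$. This is a Zariski-closed subspace of $X_{C'}$, so the preimage $Z'$ of $Z$ and the pullback of $A$ are moderate on $X'$. The map $X'\to g^{-1}(\eta)$ is surjective, and it induces algebraic extensions on the residue fields of the valuation rings. So $Z'$ has dimension $0$ over $C'$. By Lemma~\ref{dimzero}, the set $Z_\eta$ is finite and $A$ has finite stalk at $z$.

We can therefore find an affinoid \'etale neighborhood $(U,u)$ of $z$, a finite sum $M$ of shifts of $\Lambda$, and a map $\varphi:M\to A|_U$ that is an isomorphism on the stalk at $u$. The preimage of $Z_\eta$ in $U$ is finite and has no specializations. After shrinking $U$, it is $\{u\}$. Then the moderate complex $\operatorname{cone}(\varphi)\otimes\Lambda_Z|_U$ vanishes on the whole fibre of $U$ over $\eta$. By Lemma~\ref{spread}, it vanishes near $u$. So $A|_Z$ is constant on an \'etale neighborhood of $z$.
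\end{proof}

For $d=\dim X$, the \emph{canonical stratification} of $A$ is defined by $Z_d=X$ and $Z_{i-1}=N(A,Z_i)$. By Corollary~\ref{Nmod}, Lemma~\ref{dimzero} and Theorem~\ref{strat}, it has the properties listed in Theorem~\ref{main}(7).

\subsection{Truncations}

\begin{theorem}\label{trunc}
The cohomology sheaves of a moderate complex are moderate.
\end{theorem}
\begin{proof}
We may assume that $C$ is small. Put $N=2\dim X+3$. Fix a locally closed moderate subset $S$, and let $\mathcal T$ be the category of lisse complexes on $S$ whose extension by zero is moderate. It is thick, contains $\Lambda$, and is stable under $\otimes$. By the canonical stratification, it suffices to show that $\mathcal T$ is stable under truncation. By induction on the amplitude, it suffices to show that $V=\cH^0(A)$ lies in $\mathcal T$ for every $A\in\mathcal T\cap D^{\le0}$. Extension by zero is fully faithful, so $\Ext^k$ between sheaves on $S$ vanishes for $k>N$.

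The ring $\End(\Lambda_S)$ is finite, so $S$ has finitely many open and closed subsets, all of them moderate. We may thus assume that $V$ has constant rank $r$. Let $\pi:\widetilde S\to S$ be the $\mathrm{GL}_r(\Lambda)$-torsor of isomorphisms $V\to\Lambda^r$, and put $E=\pi_*\Lambda=\pi_!\Lambda$. A free resolution of the standard representation gives a resolution of $V$ by finite sums of copies of $E$. As $\Ext^{N+1}=0$, the sheaf $V$ is a summand of the part of this resolution in degrees $\ge-N$. So it suffices to prove $E\in\mathcal T$.

Put $R_m=(A^{\oplus r})^{\otimes m}\otimes^L_{\Lambda[\Sigma_m]}\Lambda$, where $\Sigma_m$ is the symmetric group. These complexes form a commutative graded ring object in $D^{\le0}(S,\Lambda)$, and $\cH^0(R_m)=\Sym^m(V^{\oplus r})$. Restricting polynomial functions from $\mathscr{H}\mathrm{om}(V,\Lambda^r)$ to $\widetilde S$ gives a ring homomorphism $\bigoplus_m\cH^0(R_m)\to E$. Let $\delta\in H^0(\widetilde S,E)$ be the idempotent corresponding to $\mathrm{id}_E$ under the adjunction $(\pi_!,\pi^*)$. It is the characteristic function of the tautological isomorphism. The sheaf $V$ is constant on $\widetilde S$, and every function on a finite $\Fl$-vector space is a polynomial. So $\delta$ lifts to an element $x\in\bigoplus_mH^0(\widetilde S,\cH^0(R_m))$.

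The spectral sequence
\[E_2^{pq}=\bigoplus_mH^p(\widetilde S,\cH^q(R_m))\Longrightarrow\bigoplus_mH^{p+q}(\widetilde S,R_m)\]
is one of graded commutative $\Fl$-algebras, and it is concentrated in the columns $0\le p\le N$. By the Leibniz rule, $d_k(y^\ell)=0$ for every $y\in E_k^{00}$. Hence $x^{\ell^N}$ survives, and it still maps to $\delta$. So $\delta$ lifts to $\bigoplus_mH^0(\widetilde S,R_m)$.

Choose a resolution of $\Lambda$ by finite free $\Lambda[\Sigma_m]$-modules, and define $R_m'\to R_m$ by keeping only its terms in degrees $\ge-N$. Then $R_m'\in\mathcal T$, and the cone of this map lies in $D^{\le-N-1}$. So $H^0(\widetilde S,R'_m)\to H^0(\widetilde S,R_m)$ is surjective, and $\delta$ lifts to a finite sum of the groups $H^0(\widetilde S,R_m')$. By adjunction, $\mathrm{id}_E$ factors through a finite sum of the $R'_m$. Thus $E\in\mathcal T$.
\end{proof}

\subsection{General ground fields and coefficients}\label{ss:general}

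\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The case $K=C$, $\Lambda=\Fl$.} Parts (3)--(7) have been proved. By Theorem~\ref{trunc}, moderate sheaves are stable under kernels, cokernels and extensions. Let $f:Y\to X$ be surjective, with $f_1:Y\times_XY\to X$ the induced map. By descent, any sheaf $F$ on $X$ is the kernel of a map $\cH^0(f_*f^*F)\to\cH^0(f_{1*}f_1^*F)$. This gives (1).

For (2), a Huber-constructible sheaf is the cokernel of a map between sheaves $u_!\Lambda$ with $u$ an \'etale morphism of spaces \cite[\S2.7]{Hub96}. A constructible sheaf on a noetherian scheme embeds in a finite sum of finite direct images of constant sheaves \cite[IX, 2.14]{SGA4}, so it is the kernel of a map between two such sums. Analytification is exact and commutes with finite direct images. In characteristic zero, finite direct images of constant sheaves generate $D^b_{zc}$ by \cite[Proposition 3.6]{BH}.

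\emph{General $K$, with $\Lambda=\Fl$.} Let $a:X_C\to X$ be the projection. It commutes with $f^*$, $f_*$, $f_!$ and $\otimes$. We claim that $\theta_A:a^*\DD A\to\DD a^*A$ is an isomorphism for moderate $A$. Let $U$ be an affinoid \'etale over $X$, with structure map $\pi$ to $\Spa K$. Then $\pi_*\DD A=\iHom(\pi_!A,\Lambda)$. The complex $\pi_!A$ has finite stalk, so its dual commutes with pullback to $C$. Thus $\theta_A$ induces an isomorphism on $R\Gamma(U_C,-)$. The open and closed subspaces of the $U_C$ form a basis of the \'etale site of $X_C$ \cite[\S\S2.3--2.4]{Hub96}, and the claim follows.

So $\DD$ preserves moderate complexes, and biduality can be checked over $C$. The formulas of Theorem~\ref{six} follow as before, and with them (1)--(6). The sets \eqref{nonlisse} commute with $a$, which preserves the function $r$. This gives (7). Compatibility with an arbitrary extension $K'/K$ can be checked over an algebraically closed field containing $K'$ and $C$, where it follows from Proposition~\ref{theta}.

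\emph{General $\Lambda$.} Over $C$, let $\mathcal A$ be the category of sheaves of $\Lambda$-modules that have a finite filtration whose graded pieces are moderate $\Fl$-sheaves. By the snake lemma and induction on the lengths of the filtrations, $\mathcal A$ is stable under kernels and cokernels. Restriction of scalars commutes with $f^*$, $f_*$ and $f_!$. It follows that $D^b_m(X,\Lambda)$ consists of the bounded complexes with cohomology in $\mathcal A$. Hence, over any $K$, a sheaf $F$ is moderate if and only if each $\ell^iF/\ell^{i+1}F$ is a moderate $\Fl$-sheaf.

Since $\Lambda$ is self-injective, restriction of scalars also commutes with $\DD$. For $\Fl$-sheaves $F$ and $G$, each $\mathscr{T}\mathrm{or}^\Lambda_i(F,G)$ is zero or $F\otimes_{\Fl}G$. So the tensor product of two moderate complexes has moderate cohomology sheaves, and it is bounded under the hypothesis of (5). All the assertions now follow by d\'evissage and the formulas of Theorem~\ref{six}. For (7), use the canonical stratification of the direct sum of the sheaves $\ell^i\cH^k(A)/\ell^{i+1}\cH^k(A)$.
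\end{proof}

\begin{proof}[Proof of Corollary~\ref{tube}]
Let $Y\subset X\times\BB^1\times\BB^m$ be defined by the equations $f_i(x)=su_i$, and let $q:Y\to\BB^1$ be the coordinate $s$. The fibre of $q$ over a classical point $s\neq0$ is $T_{|s|}$. By Theorem~\ref{main}, the complex $M=q_*(A|_Y)$ is lisse outside a finite set of closed points. So it is lisse on a punctured disc $\{0<|s|\le\varepsilon_0\}$.

Over this punctured disc, restriction gives a map from the constant complex $R\Gamma(T_{\varepsilon_0},A)$ to $M$. It is an isomorphism at classical points with $|s|=\varepsilon_0$, and hence everywhere by connectedness. Thus $R\Gamma(T_{\varepsilon_0},A)\cong R\Gamma(T_\varepsilon,A)$ for all $\varepsilon\le\varepsilon_0$. The colimit as $\varepsilon\to0$ is $R\Gamma(Z,A)$.
\end{proof}

\section{Zariski-constructible sheaves}

In this section we prove Theorem~\ref{recog}. We take $\Lambda=\Fl$ until \S\ref{ss:proofrecog}.

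\subsection{Boundaryless complexes}

Call a moderate complex $A$ \emph{boundaryless} if $A$ and $\DD A$ are overconvergent. This condition defines a thick subcategory, is local, and is unaffected by extension of the ground field. By Proposition~\ref{omega}, $\Lambda_Z$ is boundaryless for every Zariski-closed $Z$.

We record three consequences of Lemma~\ref{stalk}. Let $j:U\to X$ be a quasicompact open.
\begin{enumerate}
\item[(a)] We have $j_*\Lambda=\Lambda_{\overline U}$. This sheaf and $E_U=\Lambda_{X\smallsetminus\overline U}$ are moderate and overconvergent, and their formation commutes with pullback.
\item[(b)] A bounded complex $B$ is overconvergent if and only if, for all $U$, the fibre of $B\to j_*j^*B$ vanishes on $\overline U$. In that case the fibre is $E_U\otimes B$. Indeed, a point has only finitely many generalizations, so each of them is the most special one in some $U$.
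\item[(c)] If $B$ is overconvergent, then $B\otimes f_*A\cong f_*(f^*B\otimes A)$ for bounded $A$ and $B$. Indeed, write $f=\overline f\iota$, and check the formula for $\iota$ on stalks.
\end{enumerate}

\begin{lemma}\label{homoc}
Let $K=C$, and let $A$ be a complex on $X$ all of whose pullbacks to spaces over $X$ are boundaryless. Then $\iHom(A,B)$ is overconvergent for every overconvergent moderate $B$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the class of moderate complexes $B$, on varying $X$, such that $\iHom(A,E_U\otimes B)$ vanishes on $\overline U$ for all $U$ and all $A$ as in the statement. If $B$ is overconvergent and $H=\iHom(A,B)$, then this complex is the fibre of $H\to j_*j^*H$. By (b), an overconvergent $B$ lies in $\mathcal P$ if and only if all these $H$ are overconvergent. In particular $\omega_X\in\mathcal P$, and it suffices to show that $\mathcal P$ contains all moderate complexes. The class $\mathcal P$ is thick. By duality, the moderate complexes are generated from the dualizing complexes by $f_*$ and $f_!$. So we need only show that $\mathcal P$ is stable under these two functors.

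Let $f:Y\to X$, let $B\in\mathcal P$ be a complex on $Y$, and put $B'=f^*E_U\otimes B$. By (c) and the projection formula, $E_U\otimes f_*B=f_*B'$ and $E_U\otimes f_!B=f_!B'$. Put $H'=\iHom(f^*A,B')$. By adjunction $\iHom(A,f_*B')=f_*H'$. Using (c) for the overconvergent complex $A$, we also get
\[\iHom(A,f_!B')=\DD(A\otimes f_*\DD B')=\DD f_*(f^*A\otimes\DD B')=f_!H'.\]
By assumption $f^*\Lambda_{\overline U}\otimes H'=0$. The two projection formulas then show that $f_*H'$ and $f_!H'$ vanish on $\overline U$.
\end{proof}

\begin{proposition}\label{bl}
Boundaryless complexes are stable under $\DD$, $f^*$, $f^!$, $\otimes$ and $\iHom$. If $A$ is boundaryless and $f_!A$ is overconvergent, then $f_!A$ is boundaryless. Every moderate Zariski-constructible complex is boundaryless.
\end{proposition}
\begin{proof}
We may assume $K=C$. For a closed immersion $i$, Lemma~\ref{homoc} applies to $i_*\Lambda$, and $\iHom(i_*\Lambda,-)=i_*i^!$. So $i^!$ preserves overconvergence of moderate complexes. Any $f$ is locally a closed immersion followed by a smooth map, so the same holds for $f^!$. Since $\DD f^*=f^!\DD$, pullbacks of boundaryless complexes are boundaryless. Lemma~\ref{homoc} therefore applies to every boundaryless $A$, and the formula $\DD(A\otimes B)=\iHom(A,\DD B)$ gives stability under $\otimes$. Stability under $f^!$ and $\iHom$ follows by duality. The second assertion holds because $\DD f_!A=f_*\DD A$ is overconvergent.

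For the last assertion, d\'evissage and direct image along a closed immersion reduce us to the case $A=A_W$, where $W$ is Zariski-open and $A|_W$ is lisse. On $W$ we have $\DD A=A^\vee\otimes\omega$, so $(\DD A)_W$ is overconvergent. Hence so is $\DD A=\iHom(\Lambda_W,(\DD A)_W)$, by Lemma~\ref{homoc}.
\end{proof}

Call a closed subset $Z$ \emph{boundaryless} if $\Lambda_Z$ is. Such a set is stable under generalization. By Propositions~\ref{support} and~\ref{bl}, the support of a boundaryless complex is boundaryless. It follows that the following are boundaryless:
\begin{itemize}
\item preimages and finite intersections of boundaryless sets, and the closure of a difference of two of them;
\item the set $N(A,Z)$, if $A$ and $Z$ are boundaryless;
\item the image $f(Z)=\Supp f_*\Lambda_Z$ of a boundaryless set under a proper map;
\item a closed subset $Z\subset X$ that is contained and boundaryless in a quasicompact open $j:U\to X$, since then $j_!\Lambda_Z=j_*\Lambda_Z$.
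\end{itemize}

\subsection{A theorem of Chow type}

\begin{lemma}\label{disc}
Over an algebraically closed field $C$, a boundaryless subset $Z\subset\BB^1$ is either all of $\BB^1$ or a finite set of classical points.
\end{lemma}
\begin{proof}
The frontier $N(\Lambda_Z,\BB^1)$ of $Z$ is stable under generalization. By Corollary~\ref{Nmod}, Lemma~\ref{dimzero} and Theorem~\ref{strat}, its preimage over every algebraically closed extension $C'$ is finite. If $x$ is a nonclassical rank one point and $C'\supset K_x$, then the preimage of $x$ contains an open disc around the tautological $C'$-point. So the frontier is a finite set of classical points. Its complement is connected, and the lemma follows.
\end{proof}

For the rest of this subsection $K$ is perfect, and $p$ is its characteristic exponent, so $p=1$ in characteristic zero. A \emph{geometric point} of $S$ now means an element of $S(C')$, where $C'/K$ is an algebraically closed nonarchimedean field.

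\begin{lemma}\label{functions}
Let $S=\BB^e$, let $Y\subset S\times\BB^m$ be closed and stable under generalization, and let $G\in\mathcal O(S\times\BB^m)$. Suppose that for every geometric point $s\in S(C')$, the function $G$ takes exactly one value $g(s)$ on the $C'$-points of the fibre $Y_s$. Then $g$ is given by an element of $K\langle x_1^{1/p^\infty},\dots,x_e^{1/p^\infty}\rangle$.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$ and a rank one point $x\in S$. Let $s$ be the tautological point with values in the completed algebraic closure of $K_x$. The element $g(s)$ is Galois invariant. By the Ax--Sen--Tate theorem \cite{Ax}, it lies in the closure of the perfection of $K_x$. So there are a power $q$ of $p$ and $a,b\in\mathcal O(S)$ with $b(s)\neq0$ and $|g(s)^q-a(s)/b(s)|<\varepsilon^q$.

The rank one points of $Y$ at which $|bG^q-a|\ge\varepsilon^q|b|$ form a compact subset of the Berkovich space, and none of them lies over $x$. So on a rational domain that is a Berkovich neighborhood of $x$, the function $b$ is invertible and $|g^q-a/b|<\varepsilon^q$. By compactness we obtain a finite cover of $S$ by rational domains $V_i$, a common $q$, and $\varphi_i\in\mathcal O(V_i)$ with $|g^q-\varphi_i|<\varepsilon^q$ on $V_i$.

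The differences $\varphi_i-\varphi_j$ form a cocycle in the sheaf $\mathcal O(\varepsilon^q)$ of functions of supremum norm less than $\varepsilon^q$. By a theorem of Bartenwerfer and van der Put, $H^1(\BB^e,\mathcal O(\rho))=0$ for all $\rho>0$ (\cite[Theorem 3.15]{vdP}; see also \cite[\S1]{KST}). So there is a global $\varphi\in\mathcal O(S)$ with $|g^q-\varphi|<\varepsilon^q$ at all geometric points. Since $K$ is perfect, $\varphi^{1/q}$ lies in the stated ring, and $|g-\varphi^{1/q}|<\varepsilon$. Now let $\varepsilon\to0$.
\end{proof}

\begin{theorem}\label{chow}
Over a perfect field, every boundaryless closed subset $Z\subset X$ is Zariski-closed.
\end{theorem}
\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being trivial. The assertion is local and can be checked on irreducible components. So we may assume that $X$ is affinoid and $\mathcal O(X)$ is a domain.

\emph{Step 1: reduction to the polydisc.} It suffices to prove the following.
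\begin{itemize}
\item[$(*)$] A boundaryless subset of $\BB^d$ that misses the Gauss point lies in the zero locus of a nonzero function.
\end{itemize}
Indeed, the frontier $N(\Lambda_Z,X)$ is boundaryless, and it has dimension less than $d$ by Theorem~\ref{strat}. Apply $(*)$ to its image under a Noether normalization $X\to\BB^d$. We find that the frontier lies in a Zariski-closed subset $T\ne X$. The complement $X\smallsetminus T$ is dense. It is also connected, by the Riemann extension theorem \cite{Bar} on the normalization of $X$. So either $Z=X$ or $Z\subset T$, and in the second case induction applies.

\emph{Step 2: a projection with finite fibres.} Let $Z\subset\BB^d$ be as in $(*)$. The Gauss point is the intersection of the sets $\{|P|=1\}$, where $P$ runs over the integral polynomials with nonzero reduction. By compactness of the constructible topology, $Z\subset\{|P|<1\}$ for some $P$. After a substitution $x_i\mapsto x_i+y^{e_i}$, we may assume that $P$ is monic in the last coordinate $y$. Put $S=\BB^{d-1}$. The set $\{|P|<1\}\subset S\times\BB^1$ is closed in $S\times\PP^1$, so $Z$ is boundaryless in $S\times\PP^1$. By Lemma~\ref{disc}, every geometric fibre $Z_s$ is a finite set of classical points. Let $m$ be its cardinality for $s$ over the Gauss point $\eta\in S$.

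For $k\ge0$, let $Y_k\subset S\times(\PP^1)^k$ be the intersection of the $k$ preimages of $Z$, with the union $\Delta$ of the diagonals removed. Its closure $\overline Y_k$ is boundaryless. The fibre of $Y_k$ over $\eta$ is finite. By Lemma~\ref{spread}, applied over $C$ to $\Lambda_{Y_k}$ on quasicompact opens, every point of $\overline Y_k$ over $\eta$ is a specialization of a point of that fibre. So $\overline Y_{m+1}$ and $\overline Y_m\cap\Delta$ have no points over $\eta$, while $\overline Y_m$ has one.

The images in $S$ of these three sets are boundaryless, hence Zariski-closed by induction. Thus $\overline Y_m\to S$ is surjective, and some nonzero $h\in\mathcal O(S)$ vanishes on the images of the other two sets. If $h(s)\ne0$, then $Z_s$ has exactly $m$ points, and the fibre of $\overline Y_m$ over $s$ consists of their orderings.

\emph{Step 3: symmetric functions.} For $0\le k\le m$, let $G_k=h\cdot\sigma_k(y_1,\dots,y_m)$, where $\sigma_k$ is the $k$-th elementary symmetric polynomial. On each geometric fibre of $\overline Y_m\subset S\times\BB^m$, the function $G_k$ takes exactly one value $g_k(s)$, which is $0$ if $h(s)=0$. By Lemma~\ref{functions}, $g_k\in K\langle x_1^{1/p^\infty},\dots,x_{d-1}^{1/p^\infty}\rangle$. The polynomial
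\[F=\sum_{k=0}^m(-1)^kg_k\,y^{m-k}\]
has leading coefficient $h\neq0$ and vanishes at every geometric point of $Z$. As $Z$ is stable under generalization, $(*)$ follows once we know that $F^q\in\mathcal O(\BB^d)$ for some power $q$ of $p$. In characteristic zero the proof is therefore complete.

\emph{Step 4: bounding the denominators.} Let $p>1$. Fix $k$, and write $g=g_k=\sum_\alpha a_\alpha x^\alpha$. Suppose that the exponents of one variable, say $x_1$, occur in $g$ with unbounded denominators. Choose a geometric point $\xi\in S(C')$ over $\eta$, and expand
\[\gamma(u)=g(\xi_1+u,\xi_2,\dots,\xi_{d-1})-g(\xi)=\sum_{\beta>0}b_\beta u^\beta\in C'\langle u^{1/p^\infty}\rangle.\]
Here $b_\beta=\sum_\alpha\binom{\alpha_1}{\beta}a_\alpha\xi^\alpha\xi_1^{-\beta}$, where $\binom{\alpha_1}{\beta}\in\mathbf F_p$ is the coefficient of $u^\beta$ in $(1+u)^{\alpha_1}$. Since $\xi$ lies over the Gauss point, $|b_\beta|=\max_\alpha|\binom{\alpha_1}{\beta}a_\alpha|$. If $\alpha_1=c/p^\nu$ with $p\nmid c$, then $\binom{\alpha_1}{1/p^\nu}=c\ne0$. So $b_\beta\neq0$ for arbitrarily small $\beta>0$.

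It follows that no single term $|b_\beta|\rho^\beta$ dominates for all small $\rho$. Hence there are infinitely many $\rho\in|C'^\times|$ with $\rho<1$ for which $\max_\beta|b_\beta|\rho^\beta$ is attained at least twice. On such a circle $|u|=\rho$, the normalized reduction of $\gamma$ is not a monomial. So $\gamma$ is not a unit in the Banach algebra of the perfected circle, and it vanishes at a rank one point there. Thus the nonzero function $\gamma$ has infinitely many zeros in $\BB^1_{C'}$.

On the other hand, pull back $\overline Y_m$ along $u\mapsto(\xi_1+u,\xi_2,\dots,\xi_{d-1})$, intersect it with $\{G_k=g(\xi)\}$, and project to $\BB^1_{C'}$. The result is a boundaryless set whose rank one points are exactly the zeros of $\gamma$. This contradicts Lemma~\ref{disc}. So the denominators in every $g_k$ are bounded, and $F^q\in\mathcal O(\BB^d)$ for large $q$.
\end{proof}

\subsection{Proof of the criterion}\label{ss:proofrecog}

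\begin{proof}[Proof of Theorem~\ref{recog}]
Let $\Lambda=\Fl$. One implication is part of Proposition~\ref{bl}. Conversely, let $A$ be boundaryless. The members of its canonical stratification are boundaryless, and so they are Zariski-closed by Theorem~\ref{chow}. Hence $A$ is Zariski-constructible.

For $\Lambda=\ZZ/\ell^n$, consider the moderate $\Fl$-complex $A'=A\otimes^L_{\ZZ}\Fl$. As a complex of abelian sheaves, $A$ is a summand of $A\otimes^L_{\ZZ}\ZZ/\ell^n$. So $A$ and $A'$ generate the same thick subcategory of complexes of torsion abelian sheaves. Each of the three conditions in the theorem defines a thick subcategory there. This is standard for Zariski-constructibility \cite[Proposition 3.4]{BH} and for overconvergence. For overconvergence of the dual we may work over $C$, where $\cH^i(\DD A)$ is the sheaf associated with $U\mapsto\Hom(H_c^{-i}(U,A),\mathbf Q/\ZZ)$. This is a cohomological functor of the underlying complex of abelian sheaves. So the theorem for $A$ follows from the theorem for $A'$.
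\end{proof}

\begin{proof}[Proof of Corollary~\ref{zccor}]
Stability under $f^*$ and $\otimes$ is clear. The criterion of Theorem~\ref{recog} is self-dual, which gives stability under $\DD$, and hence under $f^!$ and $\iHom$. The complex $\DD f_!A=f_*\DD A$ is always overconvergent. So, by Theorem~\ref{recog}, $f_!A$ is Zariski-constructible exactly when it is overconvergent. If $f$ is proper, then $f_!A=f_*A$ is overconvergent.
\end{proof}

\subsection{A question}

Moderate subsets are defined through sheaves, and we have not described them by inequalities between functions.

\begin{question}
Is the class of moderate subsets independent of $\ell$? Is the set of classical points of a moderate subset always subanalytic?
\end{question}

\end{document}
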